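\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{{\sc Theorem}}[section]
\newtheorem{lemma}[theorem]{{\sc Lemma}}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Orientation in nonlocal geometric rigidity, and the sign of the Jacobian at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The fractional geometric rigidity estimate in $W^{s,p}$ compares a deformation with an isometry, which may be a reflection. We determine when the isometry can be taken to be a rotation. For limits of smooth maps with positive Jacobian this is possible exactly when $sp>n-1$, or $sp=n-1$ and $p\le n$. This answers a question of Harutyunyan and Mikayelyan. For sense-preserving injective deformations and $n\ge3$ it is possible exactly when $sp>\lfloor n/2\rfloor$. At $s=1$ we settle the remaining case $p=\lfloor n/2\rfloor$ of Haj\l asz's problem on Sobolev homeomorphisms. The Jacobian of a $W^{1,2}$ homeomorphism in $\R^4$ cannot change sign, whereas for every $n\ge5$ the Jacobian of a $W^{1,\lfloor n/2\rfloor}$ homeomorphism in $\R^n$ can.
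\end{abstract}

\section{Introduction}

Let $n\ge2$, $s\in(0,1)$ and $p\in[1,\infty)$. Let $\Omega\subset\R^n$ be a bounded uniform domain, for instance a bounded Lipschitz domain. For $u\colon\Omega\to\R^n$ set
\[
[u]_{s,p}^p=\int_\Omega\int_\Omega\frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}dxdy,\qquad
\mathcal E(u)=\int_\Omega\int_\Omega\frac{\big||u(x)-u(y)|-|x-y|\big|^p}{|x-y|^{n+sp}}dxdy.
\]
The second quantity is a bond energy of nonlinear peridynamics. Harutyunyan \cite{H} showed that weighted inequalities between such double integrals follow from unweighted ones on cubes. With Mikayelyan \cite[Theorem~2.2]{HM} he deduced the following fractional geometric rigidity estimate (FGRE), which Scott \cite[Theorem~2.1]{S} obtained independently on Lipschitz domains.

\medskip\noindent\textbf{The FGRE.} \textit{There is a constant $C=C(n,s,p,\Omega)$ such that}
\begin{equation}\label{O}
\min_{R\in \mathrm O(n)}[u-Rx]_{s,p}^p\le C\,\mathcal E(u)\qquad\textit{for all }u\in W^{s,p}(\Omega,\R^n).
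\end{equation}

In the local estimate of Friesecke, James and M\"uller \cite{FJM} the matrix $R$ is a rotation. Bond lengths do not distinguish a body from its mirror image, so the same conclusion in (\ref{O}) requires an assumption on the orientation of $u$.

\medskip\textit{Our aim is to find all exponents for which the estimate
\begin{equation}\label{SO}
\min_{R\in \mathrm{SO}(n)}[u-Rx]_{s,p}^p\le C\,\mathcal E(u)
\end{equation}
holds for orientation preserving deformations.}\medskip

Orientation can be imposed locally or globally. Recall that a continuous injective map of a domain in $\R^n$ into $\R^n$ has local degree $1$ everywhere or $-1$ everywhere. It is called sense-preserving or sense-reversing accordingly.

\begin{definition}[Admissible deformations]
The class $W^{s,p}_+$ is the closure in $W^{s,p}(\Omega,\R^n)$ of its smooth elements with $\det\nabla u>0$ in $\Omega$. The class $W^{s,p}_{\rm inj}$ consists of the continuous, injective, sense-preserving maps in $W^{s,p}(\Omega,\R^n)$.
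\end{definition}

Whether (\ref{SO}) holds on $W^{s,p}_+$ is asked in \cite[Remark~3.2]{HM}. It is noted there that the answer is negative for $sp<1$, and positive for $s=1-\frac1n$, $p=n$ by the continuity of the Jacobian \cite{BN}. On $W^{s,p}_{\rm inj}$ the question amounts to whether a sense-preserving homeomorphism can be close to a reflection in norm. For $s=1$ this is the issue behind a well-known problem of Haj\l asz, see \cite{HMa,GH}.

\medskip\noindent\textbf{Haj\l asz's problem.} \textit{Let $f\in W^{1,p}_{loc}(\Omega,\R^n)$ be a homeomorphism onto its image. Must one have $\det\nabla f\ge0$ a.e.\ or $\det\nabla f\le0$ a.e.?}\medskip

Hencl and Mal\'y \cite{HMa} used linking numbers to show that the answer is positive for $n\le3$, and for $n\ge4$ if $p>\lfloor n/2\rfloor$. For $n\ge4$, counterexamples were given by Hencl and Vejnar \cite{HV} when $p=1$, and by Campbell, Hencl and Tengvall \cite{CHT} when $1\le p<\lfloor n/2\rfloor$. At the critical exponent $p=\lfloor n/2\rfloor$, Goldstein and Haj\l asz \cite{GH} obtained a positive answer under additional hypotheses, among them Sobolev regularity of $f^{-1}$. To our knowledge the critical case itself has remained open for every $n\ge4$. We solve it, and the answer for $n=4$ is the opposite of the answer for $n\ge5$.

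We describe the arguments and their origins. Throughout the paper
\[
k=\lfloor n/2\rfloor,\qquad x=(x',x_n),\qquad \pi x=x',\qquad rx=(x',-x_n).
\]
In dimension four, linking numbers of curves and surfaces are not stable under $W^{1,2}$ convergence, since the surface can grow long thin tentacles. We add an auxiliary torus in the target that avoids the tentacles. A relation among triple linking numbers, known in the theory of surface links (see \cite{CKSS}), then expresses the unstable linking number through stable ones.

In the counterexamples we take from \cite{HV,CHT} the idea of conjugating a vertical shear by a map that squeezes a Cantor set of positive measure. A retraction of Federer--Fleming type \cite{FF} moves all the energy onto a $k$-dimensional skeleton. A shear cannot reflect this skeleton, because its projection $\pi$ has multiple points, and the main new step is to repair these at arbitrarily small cost. For odd $n$ they are isolated and have zero capacity. For even $n$ they form segments of positive capacity, and we let the sheets over a segment take turns. This costs $\sum\rho_i^{p-1}$, where the $\rho_i$ are the lengths of the turns, and the sum can be made small precisely when $p>2$. For the class $W^{s,p}_+$ we use an immersed punctured torus, as in Kirby's torus trick \cite{K}.

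The constructions need the following notions. We identify $\R^{n-1}$ with $\{x_n=0\}$.

\begin{definition}[Tame maps]
A map is tame if it is locally Lipschitz and locally semialgebraic. A homeomorphism is tame if both it and its inverse are tame maps.
\end{definition}

\begin{definition}[General position]
Let $K\subset\R^{n-1}$ be compact, possibly empty. Let $X\subset\R^n\setminus K$ be a bounded simplicial complex, equal to the union of its $k$-simplices, such that each compact subset of $\R^n\setminus K$ meets finitely many simplices. The pair $(X,K)$ is in general position if
\begin{itemize}
\item[(G1)] for any simplices $\sigma,\sigma'$ of $X$, the linear span of $\sigma-\sigma'$ either is $\R^n$ or does not contain $e_n$;
\item[(G2)] $\pi(X)\cap K=\emptyset$.
\end{itemize}
\end{definition}

On an $m$-dimensional set, the space $W^{s,p}$ is defined with the measure $\mathcal H^m$ and the kernel $|x-y|^{-m-sp}$.

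\section{Main results}

The first two theorems give the exact range of (\ref{SO}) in the two classes. The third is the solution of the critical case of Haj\l asz's problem.

\begin{theorem}[Positive Jacobian]\label{A}
Let $n\ge2$. The estimate (\ref{SO}) holds on $W^{s,p}_+$ with some constant $C$ if and only if
\[
sp>n-1,\qquad\text{or}\qquad sp=n-1\ \text{ and }\ p\le n.
\]
\end{theorem}

\begin{theorem}[Injective deformations]\label{B}
Let $n\ge3$. The estimate (\ref{SO}) holds on $W^{s,p}_{\rm inj}$ with some constant $C$ if and only if $sp>\lfloor n/2\rfloor$. If $sp\le\lfloor n/2\rfloor$, it fails already among bi-Lipschitz maps.
\end{theorem}

\begin{theorem}[Sign of the Jacobian]\label{C}\leavevmode
\begin{itemize}
\item[(i)] Let $\Omega\subset\R^4$ be any domain and let $f\in W^{1,2}_{loc}(\Omega,\R^4)$ be a sense-preserving homeomorphism onto its image. Then $\det\nabla f\ge0$ a.e.
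\item[(ii)] Let $n\ge5$, $Q=(0,1)^n$ and $\eps>0$. There are a Cantor set $\mathcal C\subset Q$ with $|Q\setminus\mathcal C|<\eps$ and a homeomorphism $f\in W^{1,\lfloor n/2\rfloor}(Q,\R^n)$ onto its image such that
\[
\nabla f=I\ \text{ a.e.\ in }\mathcal C,\qquad \det\nabla f<0\ \text{ a.e.\ in }Q\setminus\mathcal C.
\]
\end{itemize}
\end{theorem}

The negative parts of Theorems~\ref{B} and \ref{C} both rest on the next theorem, which is proved in Section~4. We write $\nabla_\sigma$ for the gradient along $\sigma$.

\begin{theorem}[Reversal around a skeleton]\label{D}
Let $(X,K)$ be in general position. There is a number $M_0=M_0(X,K)$ with the following property. In each of the two cases below there is a sense-reversing homeomorphism $\Phi$ of $\R^n$ that fixes $K$ pointwise, is tame on $\R^n\setminus K$, maps every $k$-simplex $\sigma$ of $X$ into $\pi(\sigma)\times[-M_0,M_0]$, and satisfies the stated bound.
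\begin{itemize}
\item[(a)] If $n\ge5$ and numbers $\eps_\sigma>0$ are given, then
\[
\int_{\sigma\cap\{\Phi\ne\id\}}|\nabla_\sigma\Phi|^k\,d\mathcal H^k\le\eps_\sigma\qquad\text{for every $k$-simplex }\sigma.
\]
\item[(b)] If $n\ge3$, $K=\emptyset$, $X$ is connected, $0<s<1$, $sp=k$ and $\eps>0$ is given, then $\|\Phi-\id\|_{W^{s,p}(X)}\le\eps$.
\end{itemize}
\end{theorem}

\begin{remark}
Theorem~\ref{C}(i) assumes nothing about $f^{-1}$ or about the modulus of continuity of $f$. We do not treat the class $W^{s,p}_{\rm inj}$ in the plane, and we do not track the dependence of the constant in (\ref{SO}) on $s$.
\end{remark}

\section{Proof of main results}

\subsection{Preliminaries}

We use five standard facts. In (P1) we allow $s=1$, and in the others $s<1$.
\begin{itemize}
\item[(P1)] Let continuous maps $u_j$ converge in $W^{s,p}(\Omega)$ to a smooth map $u$, and let finitely many compact smooth submanifolds $\Sigma_i\subset\Omega$ be given. Along a subsequence, $u_j\to u$ in each $W^{s,p}(\Sigma_i+a)$ for a.e.\ small $a\in\R^n$. The convergence is uniform on $\Sigma_i+a$ if $sp>\dim\Sigma_i$.
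\item[(P2)] On a cube, $[u]_{s,p}^p\le C\|u\|_{L^\infty}^{p-sp}\|\nabla u\|_{L^q}^{sp}$ whenever $q>\max(1,sp)$. Indeed, $|u(x)-u(y)|$ is bounded both by $2\|u\|_{L^\infty}$ and by $C|x-y|(g(x)+g(y))$, where $g$ is the maximal function of $|\nabla u|$.
\item[(P3)] If $u_j\to u$ in $W^{s,p}$ and $L$ is Lipschitz, then $L\circ u_j\to L\circ u$ in $W^{s,p}$, by dominated convergence.
\item[(P4)] If the $u_i$ have disjoint supports, then $[\sum u_i]_{s,p}^p\le2^{p-1}\sum[u_i]_{s,p}^p$.
\item[(P5)] If $sp<m$ with $m\in\mathbb N$, there are $s'\in(s,1)$ and $p'>p$ with $s'p'=m$. On a bounded convex domain, $W^{s',p'}$ embeds compactly into $W^{s,p}$.
\end{itemize}

\begin{lemma}\label{red}
Let $\mathcal A\subset W^{s,p}(\Omega,\R^n)$ be invariant under $u\mapsto Ru+b$ for $R\in\mathrm{SO}(n)$ and $b\in\R^n$. Then (\ref{SO}) holds on $\mathcal A$ if and only if $r$ is not in the closure of $\mathcal A$.
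\end{lemma}

\begin{proof}
If $u_j\to r$, then $\mathcal E(u_j)\le[u_j-r]_{s,p}^p\to0$, while the left side of (\ref{SO}) has a positive limit. Suppose that $r$ is not in the closure. By invariance and the Poincar\'e inequality, $[u-Rx]_{s,p}\ge c>0$ for all $u\in\mathcal A$ and $R\in\mathrm O(n)\setminus\mathrm{SO}(n)$. If the minimum in (\ref{O}) is attained at such an $R$, then
$[u-x]_{s,p}\le[u-Rx]_{s,p}+C\le(1+C/c)[u-Rx]_{s,p}$. Thus (\ref{O}) implies (\ref{SO}).
\end{proof}

\begin{lemma}\label{ann}
Let $X$ be a connected finite union of compact convex sets of dimension $m$, let $sp=m$ and let $x_0\in X$. Suppose that, for each $j\in\Z$, the map $u$ has Lipschitz constant at most $2^j\alpha_j$ on $\{x\in X:2^{-j-1}\le|x-x_0|\le2^{-j+1}\}$. Then $[u]^p_{W^{s,p}(X)}\le C(X,p)\sum_j\alpha_j^p$.
\end{lemma}

\begin{proof}
Let $A_j=\{x\in X:2^{-j-1}<|x-x_0|\le2^{-j}\}$. Pairs of points of $A_{j-1}\cup A_j$ contribute at most $C\alpha_j^p$. For $j\ge i+2$ and $(x,y)\in A_i\times A_j$ we have $|x-y|\ge2^{-i-2}$, and $|u(x)-u(y)|\le C(\alpha_i+\dots+\alpha_j)$ because $X$ meets all intermediate spheres. These pairs contribute at most $C2^{-m(j-i)}(j-i)^{p-1}(\alpha_i^p+\dots+\alpha_j^p)$. Summing over $i$ and $j$ gives the claim.
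\end{proof}

\subsection{Deformations with positive Jacobian}

\begin{proof}[Proof of Theorem~\ref{A}]
By Lemma~\ref{red} we must decide whether $r\in W^{s,p}_+$. There are four steps.

\medskip\noindent\textbf{Step 1. Sufficiency.} Suppose that smooth maps $v_j$ with $\det\nabla v_j>0$ converge to $r$. By (P1) we may assume that they converge in $W^{s,p}(\partial B)$ for a ball $B\Subset\Omega$. If $sp>n-1$, the convergence on $\partial B$ is uniform. Then $v_j|_B$ eventually has degree $-1$ at the center of $r(B)$, which is impossible.

If $sp=n-1$ and $p\le n$, then $W^{s,p}(\partial B)$ embeds into the trace space $W^{1-1/n,n}(\partial B)$. Hence $v_j=r+w_j$ on $\partial B$ with $w_j\to0$ in $W^{1,n}(B)$. As the determinant is a null Lagrangian, we reach the contradiction
\[
0<\int_B\det\nabla v_j=\int_B\det(r+\nabla w_j)\longrightarrow-|B|.
\]

\noindent\textbf{Step 2. A periodic immersion.} From now on $sp\le n-1$. We use the holonomic approximation theorem \cite[Theorem~3.1.1]{EM} in the following form. If $A$ is a polyhedron of positive codimension in $\mathbb T^n=\R^n/\Z^n$ and $F$ is a matrix, then there are a diffeomorphism $h$ of $\mathbb T^n$, isotopic to the identity, and a smooth $w\colon\mathbb T^n\to\R^n$ with $\nabla w$ as close to $F$ as we wish near $h(A)$.

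Take $F=I-r$, and let $A$ be the image of $\partial[-\frac12,\frac12]^n$. Then $\det(r+\nabla w)>0$ on an open set $O\supset h(A)$. A radial flow supported in the open cube gives a diffeomorphism $h_1$ such that $h\circ h_1$ maps $\mathbb T^n\setminus B(0,\frac14)$ into $O$. Let $H$ be a lift of $h\circ h_1$ to $\R^n$ and put $g_0=(r+w)\circ H$. Then $g_0-r$ is smooth and periodic, and $\det\nabla g_0>0$ outside the balls $B(z,\frac14)$, $z\in\Z^n$.

Let $\kappa$ be a diffeomorphism of $\R^n\setminus\Z^n$ onto the exterior of these balls, with $\kappa-\id$ periodic and $\kappa(x)=x+x/(4|x|)$ near $0$. The map $g=g_0\circ\kappa$ is smooth with positive Jacobian on $\R^n\setminus\Z^n$, and $g-r$ is periodic. With $\omega(y)=g_0(y/4)$,
\begin{equation}\label{cone}
g(x)-\omega(x/|x|)\quad\text{is Lipschitz near }0.
\end{equation}
Put $g_N(x)=g(Nx)/N$. Then $|g_N-r|\le C/N$, and $\nabla g_N$ is bounded in $L^q_{loc}$ for $q<n$. By (P2),
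\begin{equation}\label{gN}
g_N\to r\quad\text{in }W^{s,p}(\Omega).
\end{equation}

\noindent\textbf{Step 3. Avoiding one point.} In this step $sp=n-1$, so $p>1$. Fix $\Lambda\ge1$ with $\Omega\subset B(0,\Lambda/2)$ and let $D=\{|x'|\le\Lambda,\ |x_n|\le\Lambda\}$. For small $\eps$ we construct a diffeomorphism $\phi_\eps$ of $\R^n$ with positive Jacobian, which preserves every vertical line and is the identity for $|x'|\ge\eps$, such that
\begin{equation}\label{finger}
0\notin\phi_\eps(D)\subset2D,\qquad \phi_\eps\to\id\ \text{ in }W^{s,p}(D),\qquad \big[\phi_\eps/|\phi_\eps|\big]_{W^{s,p}(D)}\le C.
\end{equation}
Consider the continuous function of $t\ge0$ that equals $\delta$ on $[0,3\delta]$, then $t^2/(9\delta)$ until it reaches $\eps$, then $\eps\log t+\mathrm{const}$ until it reaches $1$, and $1$ afterwards. Choose $\delta=\delta(\eps)<\eps$ so small that it reaches $1$ before $t=\eps/2$. A slight mollification in the variable $\log t$ gives a smooth $\gamma$ with
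\[
\gamma=\delta\text{ on }[0,2\delta],\qquad\gamma=1\text{ on }[\eps,\infty),\qquad0\le t\gamma'\le2\min(\gamma,\eps),\qquad\int_0^\eps\frac{dt}{\gamma}\le C.
\]
Let $b$ be a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $t=|x'|$, set
\[
\phi_\eps(x)=\big(x',\ \gamma(t)x_n+2\Lambda\delta\,b(t/\delta)\big).
\]
The last coordinate is at least $\delta$ when $x\in D$ and $t\le\delta$. Therefore $|\phi_\eps|\ge c(\delta+t+\gamma(t)|x_n|)$ on $D$, and the first claim in (\ref{finger}) follows.

The $p$-th power of the seminorm on $D$ is bounded by a constant times the integrals of the same quantities over horizontal and vertical slices. On a horizontal slice apply Lemma~\ref{ann} to $\phi_\eps-\id$. The quadratic part of $\gamma$ and the term with $b$ contribute $C\eps^p$. The logarithmic part occupies $C/\eps$ annuli and contributes $C\eps^{p-1}$. On vertical slices, $\phi_\eps-\id$ is $1$-Lipschitz and vanishes unless $t<\eps$. This proves the second claim.

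Let $G=\phi_\eps/|\phi_\eps|$. For $t\le2\delta$ we have $|\partial_t\phi_\eps|\le C$. For $t\ge2\delta$ the vector
\[
\partial_t\phi_\eps-\frac{\gamma'}{\gamma}\phi_\eps=\Big(\Big(1-\frac{t\gamma'}{\gamma}\Big)\frac{x'}t,\ 0\Big)
\]
is bounded. In both cases $|\partial_tG|\le C/|\phi_\eps|$. Moreover $|G(x',x_n)-G(y',x_n)|=|x'-y'|/|\phi_\eps|$ if $|x'|=|y'|$. Hence Lemma~\ref{ann} applies to $G(\cdot,x_n)$ with $\alpha_j=C2^{-j}/(2^{-j}+\gamma(2^{-j})|x_n|)$ for $2^{-j}\le2\Lambda$. Since $p>1$,
\[
\sum_j\int\alpha_j^p\,dx_n\le C\sum_j\frac{2^{-j}}{\gamma(2^{-j})}\le C\int_0^{2\Lambda}\frac{dt}\gamma\le C.
\]
Finally $|G|=1$ and $|\partial_nG|\le\gamma/|\phi_\eps|\le C/|x|$, so the vertical slices contribute at most $C\int_D|x|^{-sp}dx<\infty$. This proves (\ref{finger}).

The maps $\phi_\eps$ do not depend on $(s,p)$. By (P5) it follows that
\begin{equation}\label{sub}
\phi_\eps\to\id\quad\text{and}\quad\phi_\eps/|\phi_\eps|\to x/|x|\quad\text{in }W^{s,p}(D)\qquad\text{if }sp<n-1.
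\end{equation}

\noindent\textbf{Step 4. Avoiding all singular points.} Fix $N$, and let $z_1,\dots,z_m$ be the points of $\Z^n/N$ in $\overline\Omega$, so that $m\le CN^n$. Use Step~3 in rotated coordinates whose vertical direction is parallel to no lattice vector. Put $\phi^i=z_i+\phi_\eps(\cdot-z_i)$. For small $\eps$ the vertical tubes of radius $\eps$ through the $z_i$ are disjoint, and the part of the $i$-th tube in $z_i+2D$ contains no other lattice point. Let $\iota$ equal $\phi^i$ on the $i$-th tube and the identity elsewhere. Then $\iota(\overline\Omega)$ avoids $\Z^n/N$. Thus $v=g_N\circ\iota$ is smooth with positive Jacobian on $\overline\Omega$.

We have $v-g_N=\sum u_i$, where the maps $u_i=g_N\circ\phi^i-g_N$ have disjoint supports. By (\ref{cone}) there are Lipschitz maps $L_i$, independent of $\eps$, with
\[
u_i=\frac1N\Big(\omega\Big(\frac{\phi_\eps}{|\phi_\eps|}\Big)-\omega\Big(\frac x{|x|}\Big)\Big)(\cdot-z_i)+\big(L_i\circ\phi^i-L_i\big).
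\]
The last term tends to $0$ by (P3). Now (P4), (\ref{finger}) and (\ref{sub}) give
\[
\limsup_{\eps\to0}\|v-g_N\|_{W^{s,p}}^p\le\begin{cases}0&\text{if }sp<n-1,\\ CN^{n-p}&\text{if }sp=n-1.\end{cases}
\]
By (\ref{gN}), $r\in W^{s,p}_+$ if $sp<n-1$, and also if $sp=n-1$ and $p>n$.
\end{proof}

\subsection{Linking obstructions}

Let $\alpha,\beta$ be continuous maps into $\R^n$, with disjoint images, of closed oriented manifolds whose dimensions add up to $n-1$. Their linking number $\lk(\alpha,\beta)$ is the degree of $(\alpha(x)-\beta(y))/|\alpha(x)-\beta(y)|$. It does not change under homotopies that keep the images disjoint. If both images lie in an open ball $B$ and $f\colon B\to\R^n$ is injective, continuous and sense-reversing, then
\begin{equation}\label{flip}
\lk(f\circ\alpha,f\circ\beta)=-\lk(\alpha,\beta).
\end{equation}
Indeed, $(x,y)\mapsto x-y$ is a homotopy equivalence from $\{(x,y)\in B^2:x\ne y\}$ to $\R^n\setminus\{0\}$, and with respect to it $f(x)-f(y)$ has degree $-1$.

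\begin{proof}[Proof of Theorem~\ref{B}, sufficiency]
This is the argument of \cite{HMa}. Let $sp>k$ and suppose that $u_j\in W^{s,p}_{\rm inj}$ converge to $r$. Take two linked spheres of dimensions $k$ and $n-1-k\le k$ in a ball of $\Omega$. By (P1), after a translation and along a subsequence, $r\circ u_j\to\id$ uniformly on both. This contradicts (\ref{flip}), and Lemma~\ref{red} applies.
\end{proof}

For the critical case in $\R^4$ we need the triple linking relation. We include its short proof.

\begin{lemma}\label{triple}
Let $g_i\colon\Sigma_i\to\R^4$, $i=1,2,3$, be smooth maps of closed oriented surfaces with pairwise disjoint images. For $i\ne j$ define $\lambda_{ij}\in H^1(\Sigma_i)$ on loops $c$ by $\lambda_{ij}(c)=\lk(g_i\circ c,g_j)$. Then
\begin{equation}\label{rel}
\int_{\Sigma_1}\lambda_{12}\wedge\lambda_{13}+\int_{\Sigma_2}\lambda_{23}\wedge\lambda_{21}+\int_{\Sigma_3}\lambda_{31}\wedge\lambda_{32}=0.
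\end{equation}
\end{lemma}

\begin{proof}
Take disjoint neighborhoods $N_i$ of the images. Mollifying the current carried by $g_i$ gives a closed $2$-form $\mu_i$, compactly supported in $N_i$, with $\int\mu_i\wedge\alpha=\int_{\Sigma_i}g_i^*\alpha$ for every closed $2$-form $\alpha$ on $N_i$. Since $H^2_c(\R^4)=0$, we have $\mu_i=d\omega_i$ with $\omega_i$ compactly supported. For $i\ne j$ the form $\omega_j$ is closed on $N_i$, and $g_i^*\omega_j$ represents $\lambda_{ij}$ up to a universal sign. Now integrate over $\R^4$ the identity
\[
d(\omega_1\wedge\omega_2\wedge\omega_3)=\mu_1\wedge\omega_2\wedge\omega_3+\mu_2\wedge\omega_3\wedge\omega_1+\mu_3\wedge\omega_1\wedge\omega_2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}(i)]
There are three steps.

\medskip\noindent\textbf{Step 1. The model link.} Write points of $\R^4$ as $(z,w)\in\mathbb C^2$. Let $\Sigma_1$ be the torus $\{|z|=|w|=1\}$. Let the sphere $\Sigma_2$ and the torus $\Sigma_3$ be the boundaries of the three-dimensional sets
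\[
D_2=\{z\in\R,\ (z-3)^2+|w|^2\le9\},\qquad D_3=\{w\in\R,\ (|z|-1)^2+(w-1)^2\le\rho^2\}.
\]
For small $\rho$ the three surfaces are disjoint. They lie in $B=B(0,10)$, and we fix $d>0$ such that their mutual distances exceed $10d$. Denote by $\lambda^0_{ij}$ the classes belonging to the inclusion maps. The sets $D_2$ and $D_3$ meet $\Sigma_1$ transversally in the circles $\{z=1\}$ and $\{w=1\}$, which cross once. Hence
\begin{equation}\label{one}
\int_{\Sigma_1}\lambda^0_{12}\wedge\lambda^0_{13}=\pm1.
\end{equation}
On each of the tori $\Sigma_1$ and $\Sigma_3$ fix two circles generating its first homology.

\medskip\noindent\textbf{Step 2. Blow-up.} Suppose that $\det\nabla f<0$ on a set of positive measure, and let $x_0$ be an $L^2$ Lebesgue point of $\nabla f$ in this set. For suitable constants $c_j$ the maps
\[
f_j(x)=j\,\nabla f(x_0)^{-1}f(x_0+x/j)-c_j
\]
are injective and sense-reversing, and converge to $\id$ in $W^{1,2}(B)$. By (P1), after a small translation and along a subsequence, $f_j\to\id$ in $W^{1,2}(\Sigma_1\cup\Sigma_2)$ and uniformly on the two circles in $\Sigma_1$.

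The compact sets $f_j(\Sigma_1)$ and $f_j(\Sigma_2)$ are disjoint. Approximate $f_j$ on $\Sigma_1\cup\Sigma_2$, both uniformly and in $W^{1,2}$, by a smooth map $g=g^{(j)}$. If the approximation is close enough, the two convergence properties persist, $g(\Sigma_1)\cap g(\Sigma_2)=\emptyset$, and (\ref{flip}) gives
\begin{equation}\label{l12}
\lambda_{12}=-\lambda^0_{12}
\end{equation}
for $g_1=g|_{\Sigma_1}$ and $g_2=g|_{\Sigma_2}$. With $E=\{x\in\Sigma_1\cup\Sigma_2:|g(x)-x|\ge d\}$, strong convergence yields
\[
\eta_j:=\int_E(1+|\nabla g|^2)\,d\mathcal H^2\longrightarrow0.
\]

\noindent\textbf{Step 3. Placing the third surface.} We look for $a\in B(0,d)$ such that
\begin{itemize}
\item[(1)] $\Sigma_3+a$ does not meet $g(\Sigma_1\cup\Sigma_2)$;
\item[(2)] for both circles $c\subset\Sigma_3$, the set $c+a$ contains no point $x+t(g(x)-x)$ with $x\in\Sigma_1\cup\Sigma_2$ and $0\le t\le1$.
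\end{itemize}
If (1) fails, then $a=g(x)-y$ with $(x,y)\in E\times\Sigma_3$. By the area formula such $a$ form a set of measure at most $C\eta_j$. If (2) fails, then $a=x+t(g(x)-x)-y$ with $x\in E$, $y\in c$ and $t|g(x)-x|\le C$. This function of $(x,t,y)$ has Jacobian at most $C|g(x)-x|(1+|\nabla g|^2)$. Integrating first in $t$, we see that these $a$ also form a set of measure at most $C\eta_j$. So a suitable $a$ exists for large $j$.

Put $g_3=\id+a$ on $\Sigma_3$. By (1), Lemma~\ref{triple} applies. By (2), $\lambda_{31}=\lambda^0_{31}$ and $\lambda_{32}=\lambda^0_{32}$. By the uniform convergence on the circles in $\Sigma_1$, also $\lambda_{13}=\lambda^0_{13}$. The middle term of (\ref{rel}) vanishes because $H^1(\Sigma_2)=0$. Comparing (\ref{rel}) for $(g_1,g_2,g_3)$ and for the inclusions, we obtain
\[
\int_{\Sigma_1}\lambda_{12}\wedge\lambda^0_{13}=\int_{\Sigma_1}\lambda^0_{12}\wedge\lambda^0_{13}.
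\]
This contradicts (\ref{one}) and (\ref{l12}).
\end{proof}

\subsection{From skeleta to domains}

Let $\mathcal T$ be a locally finite triangulation by $n$-simplices from finitely many similarity classes, which depend only on $n$. Let $X$ be its $k$-skeleton. The vertices of an $n$-simplex $\Delta$ of the barycentric subdivision are barycenters of faces of dimensions $0,\dots,n$. The first $k+1$ of them span a simplex $A\subset X$, and the others span a simplex $B$. Let $Y$ be the union of all the simplices $B$. Points of $\Delta$ have the form
\begin{equation}\label{join}
x=(1-t)a+tb,\quad a\in A,\ b\in B,\ t\in[0,1],\qquad dx=c_\Delta\, t^{n-k-1}(1-t)^k\,dt\,da\,db.
\end{equation}
The quantities $t$, $(1-t)a$ and $tb$ are continuous in $x$ and affine on each $\Delta$. Given a function $\delta\colon Y\to(0,1]$ that is affine on each $B$, define
\[
P_\delta(x)=(1-t_\delta)a+t_\delta b,\qquad t_\delta=\frac{\delta(b)t}{1-t+\delta(b)t},\qquad\qquad P_0(x)=a\quad(t<1).
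\]
The map $P_\delta$ is a sense-preserving homeomorphism. It maps each $\Delta$ onto itself and is bi-Lipschitz there, the inverse being given by the same formula with $1/\delta$.

\begin{lemma}\label{retr}
Fix $\Delta$ and let $\bar\delta=\max_B\delta\to0$. Then $|\nabla P_\delta|\le C(n)/(1-t)$, and $P_\delta\to P_0$ in $W^{1,q}(\Delta)$ for $1\le q<k+1$. If $\Phi$ is Lipschitz and semialgebraic on $\Delta$, then
\[
\limsup_{\bar\delta\to0}\int_\Delta|\nabla(\Phi\circ P_\delta)|^kdx\le C(n)(\operatorname{diam}\Delta)^{n-k}\int_A|\nabla_A\Phi|^kd\mathcal H^k.
\]
\end{lemma}

\begin{proof}
Scale $\Delta$ to unit diameter. Then $|\nabla a|\le C/(1-t)$, $|\nabla b|\le C/t$ and $|\nabla t|\le C$. Since $1-t+\delta t\ge\max(\delta,1-t)$, we have
\begin{equation}\label{small}
t_\delta|\nabla b|+|\nabla t_\delta|\le\frac{C\bar\delta}{1-t}+\frac{C\delta}{(1-t+\delta t)^2}\le\frac C{1-t}.
\end{equation}
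The middle expression tends to $0$ for $t<1$, and $(1-t)^{-1}\in L^q(\Delta)$ by (\ref{join}). So the left side tends to $0$ in $L^q$, which gives the claims on $P_\delta$.

Let $F(a,b,\tau)=\Phi((1-\tau)a+\tau b)$. Then
\[
\nabla(\Phi\circ P_\delta)=\partial_aF\,\nabla a+\partial_bF\,\nabla b+\partial_\tau F\,\nabla t_\delta,
\]
with the derivatives of $F$ taken at $\tau=t_\delta$. As $|\partial_bF|\le C_\Phi\tau$, the last two terms tend to $0$ in $L^k$ by (\ref{small}). For a.e.\ $(a,b)$ the function $\tau\mapsto\partial_aF(a,b,\tau)$ is defined for small $\tau>0$, bounded and semialgebraic. By the monotonicity theorem \cite[Chapter~3]{vdD} it has a limit as $\tau\to0$. Since $F(a,b,\tau)\to\Phi(a)$ uniformly, this limit is $\nabla_A\Phi(a)$ for a.e.\ $(a,b)$. Dominated convergence and (\ref{join}) finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}, necessity]
By Lemma~\ref{red} it suffices to approximate $\id$ by sense-reversing bi-Lipschitz maps on a ball containing $\Omega$. By (P5) we may assume $sp=k$. Take a large concentric cube $Q$ with a standard triangulation of mesh $1/N$. Rotate it so that (G1) holds, which only requires $e_n$ to avoid finitely many proper subspaces. We have $|P_0-\id|\le C/N$, and $\|\nabla P_0\|_{L^q(Q)}\le C$ for a fixed $q\in(k,k+1)$. By (P2), $P_0-\id$ is small in $W^{s,p}(Q)$ for large $N$. Fix such an $N$.

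We claim that every Lipschitz map $u$ on $X$ satisfies
\begin{equation}\label{transfer}
\|u\circ P_0\|_{W^{s,p}(Q)}\le C_N\|u\|_{W^{s,p}(X)}.
\end{equation}
Write $\tau=1-t$. The closure of each fiber $F_a=P_0^{-1}(a)$ is a finite union of $(n-k)$-simplices, and (\ref{join}) gives $dx\le C\tau^k\,d\mathcal H^{n-k}|_{F_a}\,d\mathcal H^k(a)$. This settles the $L^p$ norm. For the seminorm, by symmetry we consider only $x\in F_a$ and $y\in F_{a'}$ with $\tau(y)\le\tau(x)$. Since $\tau$ and $\tau P_0$ are Lipschitz, $|x-y|\ge c\,\tau(x)|a-a'|$. Therefore
\[
\int_{F_{a'}\cap\{\tau\le\tau(x)\}}\frac{\tau(y)^k\,d\mathcal H^{n-k}(y)}{|x-y|^{n+k}}\le\frac{C}{\tau(x)^{k}|a-a'|^{2k}}.
\]
Integration over $F_a$ with the weight $\tau(x)^k$ leaves $C|a-a'|^{-2k}$, and (\ref{transfer}) follows.

By Theorem~\ref{D}(b) and (\ref{transfer}) we can choose $\Phi$ so that $\Phi\circ P_0-P_0$ is small in $W^{s,p}(Q)$. Finally let $\delta$ be constant and tend to $0$. By Lemma~\ref{retr}, (P2) and (P3), the sense-reversing bi-Lipschitz maps $\Phi\circ P_\delta$ converge to $\Phi\circ P_0$.
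\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}(ii)]
There are three steps.

\medskip\noindent\textbf{Step 1. The Cantor set and the skeleton.} Starting from $\overline Q$, replace each cube repeatedly by $2^n$ disjoint closed cubes in its interior, one in each dyadic child. Choose their sizes so that the limit set $\mathcal C$ satisfies $|Q\setminus\mathcal C|<\eps$. Construct a second Cantor set $K$ from $\overline Q$ in the same way, but with all the cubes centered on the diagonal line $\ell$ and with sizes tending to zero.

Two corresponding cubes are related by a piecewise affine homeomorphism that is a homothety on the boundary and matches their $2^n$ subcubes by homotheties. To obtain it, shrink the subcubes, move them one at a time along polygonal paths, and expand them. Iterating, we get a homeomorphism $h$ of $\R^n$ with $h(\mathcal C)=K\subset\ell$ that is locally piecewise affine outside $\mathcal C$.

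Decompose $\overline Q\setminus\mathcal C$ into the maximal dyadic cubes whose diameter does not exceed their distance to $\mathcal C$. Neighboring cubes have comparable sizes. Coning their faces in order of increasing dimension gives a triangulation $\mathcal T$ as above, and we let $X$ be its $k$-skeleton. After subdivision, $h(X)$ is a simplicial complex that is locally finite outside $K$.

For a simplex $\sigma$ of $h(X)$, the linear span of $\sigma\cup\ell$ has dimension at most $k+2<n$. Choose a vector $e$ outside all these subspaces and outside all proper subspaces of the form $\operatorname{span}(\sigma-\sigma')$; there are only countably many. Composing $h$ with a linear isomorphism, we may assume that $e=e_n$ and $\ell\subset\R^{n-1}$. Then $(h(X),K)$ is in general position.

\medskip\noindent\textbf{Step 2. The reversal.} Let $\Phi$ be given by Theorem~\ref{D}(a) for this pair, and put $\widetilde\Phi=h^{-1}\circ\Phi\circ h$. This homeomorphism is sense-reversing, fixes $\mathcal C$ pointwise and is tame outside $\mathcal C$.

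Let $A\subset X$ be as in (\ref{join}). The map $h$ is bi-Lipschitz on $A$, and $h(A)$ is covered by finitely many $k$-simplices $\sigma$. By (G2), $h^{-1}$ is Lipschitz on each compact set $\pi(\sigma)\times[-M_0,M_0]$, and these sets do not depend on the numbers $\eps_\sigma$. We can therefore choose the $\eps_\sigma$ so small that $|\nabla_A\widetilde\Phi|^k$ has integral at most $\mathcal H^k(A)$ over $A\cap\{\widetilde\Phi\ne\id\}$. Then
\begin{equation}\label{skel}
\int_A|\nabla_A\widetilde\Phi|^kd\mathcal H^k\le C(n)\mathcal H^k(A)\qquad\text{for every }A.
\end{equation}

\noindent\textbf{Step 3. Squeezing toward the skeleton.} Each vertex of $Y$ lies in finitely many simplices $\Delta$. By Lemma~\ref{retr} and (\ref{skel}), the values of $\delta$ at these vertices can be chosen so small that $f=\widetilde\Phi\circ P_\delta$ satisfies
\[
\int_\Delta|\nabla f|^kdx\le C(n)|\Delta|\qquad\text{for every }\Delta.
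\]
Hence $\nabla f\in L^k(Q\setminus\mathcal C)$. Since $|P_\delta(x)-x|\le\operatorname{dist}(x,\mathcal C)$, the map $P_\delta$ extends by the identity on $\mathcal C$ to a homeomorphism of $\overline Q$. Thus $f$ is a sense-reversing homeomorphism of $Q$ onto its image, equal to the identity on $\mathcal C$. It is locally bi-Lipschitz in $Q\setminus\mathcal C$, so $\det\nabla f<0$ a.e.\ there.

Let $v$ be a component of $f-\id$. It is continuous and vanishes on $\mathcal C$. For $\lambda>0$ the function $(|v|-\lambda)_+\operatorname{sign}v$ vanishes near $\mathcal C$, and its gradient is bounded by $|\nabla v|\mathbf 1_{Q\setminus\mathcal C}$. Letting $\lambda\to0$, we conclude that $f\in W^{1,k}(Q,\R^n)$ and $\nabla f=I$ a.e.\ in $\mathcal C$.
\end{proof}

\section{Reversal around a skeleton}

The map $\Phi$ will be $r\circ\Psi\circ\theta$. Here $\theta$ preserves each simplex of $X$, and $\Psi$ is increasing on each vertical line but agrees with $r$ on most of $X$.

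In case (a) put $p=k$, and call $\int_\sigma|\nabla_\sigma u|^kd\mathcal H^k$ the energy of $u$ on $\sigma$. In case (b) the energy of $u$ is $[u]^p_{W^{s,p}(X)}$. The assumptions on the dimension give, in both cases,
\begin{equation}\label{p}
p>1,\qquad\text{and}\qquad p>2\ \text{ if $n$ is even}.
\end{equation}
For $\rho>0$ and $L\in\mathbb N$ let $\beta_{\rho,L}(t)$ equal $j/L$ at $t=2^{-j}\rho$ for $j=0,\dots,L$, be affine between these points, and be constant beyond them. Then $|\beta_{\rho,L}'(t)|\le 2/(Lt)$, and $\beta_{\rho,L}'$ vanishes outside $L$ dyadic intervals.

\begin{proof}[Proof of Theorem~\ref{D}]
There are five steps.

\medskip\noindent\textbf{Step 1. Multiple points of the projection.} Let $U=\R^{n-1}\setminus K$. Only finitely many simplices of $X$ lie over a compact subset of $U$. By (G1), $\pi$ is injective on each simplex.

Let $\sigma\ne\sigma'$ be relatively open simplices such that $\pi(\sigma)\cap\pi(\sigma')\ne\emptyset$. By (G1), $\sigma-\sigma'$ spans $\R^n$. The affine map $(x,y)\mapsto\pi(x-y)$ on the product of their affine hulls has an image that contains $0$ and spans $\R^{n-1}$. It is therefore onto, and the convex set $\pi(\sigma)\cap\pi(\sigma')$ has dimension
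\[
\dim\sigma+\dim\sigma'-(n-1)\le1.
\]
This set is a point, except when $n=2k$ and both simplices have dimension $k$, in which case it is an open segment.

Let $Z$ consist of these points, the endpoints of these segments, and the crossing points of non-collinear segments. The set $Z$ is locally finite in $U$. The remaining points with more than one preimage in $X$ form a locally finite family of disjoint open segments $I$ with endpoints in $Z$, and there are none if $n$ is odd. Over each $I$, the set $X$ consists of finitely many disjoint open segments. Each of them lies in the relative interior of a $k$-simplex and projects onto $I$.

Let $(\varphi_i)$ be the hat functions of a locally finite triangulation of $U$ whose supports $S_i$ satisfy $\operatorname{diam}S_i\le\min(1,\operatorname{dist}(S_i,K))$. Put $X_i=X\cap\pi^{-1}(S_i)$ and
\[
M=\sum_i\varphi_i\,\Big(\operatorname{diam}S_i+\max_{x\in X_i}|x_n|\Big),
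\]
where an empty maximum is $0$. The function $M$ is positive, bounded and tame on $U$, and $|x_n|\le M(x')$ on $X$. By (G2), the only points of the compact set $X\cup K$ over $K$ are those of $K$. Hence $M(z)\to0$ as $z\to K$. We take $M_0=3\sup M$.

\medskip\noindent\textbf{Step 2. The isolated points.} Choose a locally finite family of disjoint closed balls $\overline B(z,\rho_z)\subset U$, $z\in Z$. Take them so small that $\overline B(z,\rho_z)$ meets the projection of a closed simplex only if $z$ belongs to it. Put
\[
\eta=1-\sum_{z\in Z}\beta_{\rho_z,L_z}(|\cdot-z|).
\]
This tame function has values in $[0,1]$ and vanishes near $Z$. Near each of the finitely many points $x_0\in X$ over $z$, the distances $|\pi x-z|$ and $|x-x_0|$ are comparable on $X$. So the term of $\eta\circ\pi$ indexed by $z$ has energy at most $C_zL_z^{1-p}$, by direct integration in case (a) and by Lemma~\ref{ann} in case (b). Since $p>1$, both its energy and the measure of its support in $X$ can be made as small as we wish.

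\medskip\noindent\textbf{Step 3. The segments.} Fix a segment $I$ and a compact segment $I'\subset I$ containing $I\cap\operatorname{supp}\eta$. For $z\in I'$ let $z_1,\dots,z_m$ be the points of $X$ over $z$, in order of increasing height. Let $\zeta\colon I'\to[1,m]$ be a sawtooth function that oscillates between $1$ and $m$ with a short period and equals $1$ at the endpoints. Define
\[
B^+=\{z_j:z\in I',\ j\ge\zeta(z)+\tfrac12\},\qquad B^-=\{z_j:z\in I',\ j\le\zeta(z)-\tfrac12\}.
\]
These closed sets are disjoint, and
\begin{equation}\label{turns}
z\in I',\ \ i<j\quad\Longrightarrow\quad z_j\in B^+\ \text{ or }\ z_i\in B^-.
\end{equation}
Since $\zeta$ takes every value $j$ in every period, $B^+\cup B^-$ is a finite union of disjoint closed intervals whose lengths tend to zero with the period.

For each such interval, with midpoint $c$ and length $2\rho$, choose $R\in(\rho,2\rho)$ close to $\rho$. If the periods are short enough, all the balls $\overline B(c,R)\subset\R^n\setminus K$, for all segments $I$, are disjoint and form a locally finite family outside $K$. Moreover each of them meets $X$ in a flat $k$-disc inside one simplex.

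Let $L=\lceil1/\rho\rceil$. In $B(c,R)$ let $\theta$ be the radial homeomorphism whose profile maps $[0,2^{-L}\rho]$ onto $[0,\rho]$ and $[2^{-L}\rho,R]$ onto $[\rho,R]$, affinely on each piece. Let $\widetilde\psi=\pm\beta_{\rho,L}(|\cdot-c|)$ there, with the sign of the set $B^\pm$ that contains the interval. Outside the balls put $\theta=\id$ and $\widetilde\psi=0$. Then $\theta$ is a sense-preserving homeomorphism of $\R^n$, tame outside $K$, that preserves every simplex of $X$. The function $\psi=\widetilde\psi\circ\theta^{-1}$ satisfies $|\psi|\le1$, and $\psi=\pm1$ on $B^\pm$.

In $B(c,R)$ we have $|\nabla\theta|\le C\rho/\max(|x-c|,2^{-L}\rho)$. By direct integration or by Lemma~\ref{ann}, this ball contributes at most
\[
C\big(\rho^pL+L^{1-p}\big)\le C\rho^{p-1}
\]
to the energies of $\theta-\id$ and $\widetilde\psi$. These contributions add up, by (P4) in case (b). The radii belonging to $I$ have a bounded sum, and $p>2$ by (\ref{p}). Therefore
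\begin{equation}\label{sum}
\sum\rho^{p-1}\le C_I\,(\max\rho)^{p-2}\longrightarrow0\qquad\text{as the period tends to }0.
\end{equation}

\noindent\textbf{Step 4. The shear.} On $X$ define
\[
V(x)=2\eta(x')\big(\psi(x)M(x')-(1-|\psi(x)|)\,x_n\big).
\]
Then $|V|\le2\eta M$, and $V=\pm2\eta M$ on $B^\pm$. If a fiber of $\pi$ in $X$ has more than one point, then either $\eta$ vanishes there or (\ref{turns}) applies. So $V$ is nondecreasing in $x_n$ on every fiber. We extend it with the same property.

Let $d(x,y)=|x'-y'|+(x_n-y_n)_+$, so that $V(x)\le V(y)$ for $x,y\in X$ with $d(x,y)=0$. The set $X_i$ is a finite union of compact convex polytopes. On the product of two of them, either $d$ has a positive lower bound, or the distance from $(x,y)$ to the polytope $\{d=0\}$ is at most $Cd(x,y)$. The latter is Hoffman's bound \cite{Ho} for systems of linear inequalities. As $V$ is Lipschitz on $X_i$, it follows that $V(x)-V(y)\le\Lambda_id(x,y)$ on $X_i\times X_i$ for some $\Lambda_i$. Hence
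\[
V_i(x)=\min_{y\in X_i}\big(V(y)+\Lambda_id(x,y)\big)
\]
is Lipschitz and semialgebraic on $\R^n$, nondecreasing in $x_n$, and equal to $V$ on $X_i$. Put $V_i=0$ if $X_i=\emptyset$. Let $\overline V$ be the truncation of $\sum\varphi_i(x')V_i(x)$ to $[-2M(x'),2M(x')]$. It is a tame extension of $V$ to $U\times\R$ and is nondecreasing in $x_n$.

Let $\chi$ equal $1$ on $[-1,1]$, vanish outside $[-5,5]$ and be affine in between. Set
\[
\Psi(x)=x+\chi\big(x_n/M(x')\big)\overline V(x)\,e_n\quad\text{on }U\times\R,\qquad\Psi=\id\quad\text{on }K\times\R.
\]
Then $\partial_n\Psi_n\ge\frac12$ and $|\Psi-\id|\le2M$, and $\Psi=\id$ where $|x_n|\ge5M(x')$. Since $M\to0$ at $K$, the map $\Psi$ is a sense-preserving homeomorphism of $\R^n$, tame outside $K$. Thus $\Phi=r\circ\Psi\circ\theta$ is sense-reversing, fixes $K$, is tame outside $K$, and maps each $\sigma$ into $\pi(\sigma)\times[-M_0,M_0]$.

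\medskip\noindent\textbf{Step 5. The estimates.} On $X$ we have $\Phi=\Xi(\theta,\widetilde\psi,\eta\circ\pi\circ\theta)$, where
\[
\Xi(y,\alpha,\lambda)=\Big(y',\ -y_n-2\lambda\big(\alpha M(y')-(1-|\alpha|)y_n\big)\Big).
\]
The map $\Xi$ is locally Lipschitz and $\Xi(y,0,1)=y$.

In case (b) the set $Z$ and the family of segments are finite. By Step~2 and (P3) we can choose $\eta$ so that $\Xi(\id,0,\eta\circ\pi)$ is close to $\id$ in $W^{s,p}(X)$. By (\ref{sum}) and (P3), $\Phi$ converges to this map as the periods tend to zero.

In case (a) fix $\sigma$. Outside the balls of Step~3 we have $\Phi=\id$ where $\eta\circ\pi=1$, and $|\nabla_\sigma\Phi|\le C_\sigma(1+|\nabla_\sigma(\eta\circ\pi)|)$ elsewhere. By Step~2 this part of the integral is less than $\eps_\sigma/2$ for a suitable choice of the $\rho_z$ and $L_z$. With $\eta$ now fixed, $|\nabla_\sigma\Phi|\le C_{\sigma,\eta}(|\nabla\theta|+|\nabla\widetilde\psi|)$ in the balls. By (\ref{sum}) that part is less than $\eps_\sigma/2$ for short periods. Each point $z$ and each segment $I$ affects finitely many simplices, and each simplex is affected by finitely many of them. So the choices can be made for all $\sigma$ at once.
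\end{proof}

\section{Applications to nonlinear and nonlocal elasticity}

\noindent\textbf{The answer to Haj\l asz's problem.} Combine Theorem~\ref{C} with the results of \cite{HMa,CHT} quoted in Section~1, and let $1\le p<\infty$. All $W^{1,p}_{loc}$ homeomorphisms between domains in $\R^n$ have a Jacobian of one sign if and only if
\[
n\le3,\qquad\text{or}\qquad n=4\ \text{ and }\ p\ge2,\qquad\text{or}\qquad n\ge5\ \text{ and }\ p>\lfloor n/2\rfloor.
\]

\noindent\textbf{The Ball--Evans problem.} This problem asks whether Sobolev homeomorphisms can be approximated in norm by diffeomorphisms. For $n\ge5$ the map of Theorem~\ref{C}(ii) is not a limit in $W^{1,\lfloor n/2\rfloor}_{loc}(Q)$ of diffeomorphisms or of piecewise affine homeomorphisms. Otherwise its gradient would be an a.e.\ limit of gradients whose determinants all have the same sign. For these dimensions, the negative answer of \cite{HV,CHT} thus extends to the critical exponent.

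\medskip\noindent\textbf{Non-interpenetration in peridynamics.} Let $n=3$ and $1<sp<2$. By Theorem~\ref{A} and Lemma~\ref{red}, the mirror image of a body is a limit of smooth deformations with positive Jacobian and vanishing bond energy. By Theorem~\ref{B}, sense-preserving injective deformations with vanishing bond energy approach the proper rigid motions, at the linear rate (\ref{SO}). In this range, therefore, global injectivity restores the rotation group in the rigidity estimate, while local invertibility does not. For $sp\le1$ neither condition does.

\end{document}
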